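# The No-U-Turn Sampler mixes rapidly on every smooth target with a Poincaré inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existing mixing bounds for the No-U-Turn Sampler (NUTS) either require a Gaussian target or rest on hypotheses that force the U-turn rule to stop at a predictable depth. We remove both restrictions. For every smooth target with a Poincaré inequality and condition number $\kappa$, multinomial and biased-progressive NUTS mix from a warm start in $\widetilde O(\kappa)$ iterations, however large the maximum tree depth is. This rate is sharp. The step size may be of order $d^{-1/4}$ if the Hessian is Frobenius-Lipschitz, and $d^{-1/2}$ otherwise. For log-concave targets we show that orbits of duration $T$ give mixing time $\widetilde\Theta(1+C_P/T^2)$, where $C_P$ is the Poincaré constant. We deduce that NUTS achieves the diffusive-to-ballistic speed-up when the average curvature is small.

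## 1. Introduction

NUTS [HG14, Bet17] is the default sampler of Stan, PyMC and other probabilistic programming systems. It doubles a leapfrog orbit of step size $h$ until the orbit makes a U-turn or contains $2^K$ states. It then selects a state from the final orbit $O$, by either the multinomial or the biased-progressive rule. Section 2 gives the definition. All our results hold for both rules, with no added laziness.

Let $\mu=e^{-U}dx$ be a probability measure on $\mathbb R^d$, with $U\in C^2$ and $J=\nabla^2U$. We assume
$$\|J(x)\|_{\rm op}\le L,\qquad \|J(x)-J(y)\|_F\le L_H|x-y|,\qquad \operatorname{Var}_\mu f\le C_P\,\mu(|\nabla f|^2).$$
The value $L_H=\infty$ is allowed, and $U$ need not be convex. If $U$ is $m$-strongly convex, one can take $C_P=1/m$. Put
$$\kappa=LC_P,\qquad \gamma=L_H/L^{3/2},\qquad \bar L=\mu(\Delta U)/d=\mu(|\nabla U|^2)/d .$$
Cauchy–Schwarz in the identity $d=\mu((x-\mu x)\cdot\nabla U)$ shows that $1/C_P\le\bar L\le L$.

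Let $P$ be the NUTS kernel. Let $t_{\rm mix}(\varepsilon,M)$ be the least $j$ such that $\mathrm{TV}(\nu P^j,\mu)\le\varepsilon$ whenever $\|d\nu/d\mu\|_{L^2(\mu)}\le M$. Throughout, $\varepsilon\in(0,1/2)$ and $M\ge1$. The letters $c,C$ and the symbol $\lesssim$ refer to universal constants.

### Previous results

Durmus et al. [DGKSV23] proved qualitative ergodicity results. The quantitative results are as follows.

* **Standard Gaussian.** Bou-Rabee and Oberdörster [BO24] proved a bound of $\widetilde O(d^{1/4})$ gradient evaluations, for step sizes that avoid certain resonances. Gruffaz et al. [G+26] extended it to biased-progressive selection.
* **Two-scale Gaussians.** Oberdörster [O25] found both accelerated and non-accelerated regimes. He asked whether NUTS achieves the diffusive-to-ballistic speed-up, and left non-Gaussian targets open.
* **Strongly log-concave targets, conditionally.** Balasubramanian [Bal26] assumes a sign condition on the mean U-turn diagnostic ("profile separation"), together with bounds on its stochastic and numerical errors. These force a common orbit duration $T_\star$. With $a_\star=\sqrt m\,T_\star$, he obtains $\widetilde O(1+a_\star^2\kappa^2(1+\gamma)^{4/3})$ iterations for multinomial selection and $\widetilde O(1+a_\star^4\kappa^3(1+\gamma)^2)$ for biased-progressive selection.

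To my knowledge, no earlier bound covers all strongly log-concave targets, even for bounded $\kappa$ and $\gamma$. The general results for Hamiltonian samplers in [CGJ, B26a, B26b, O26] use integration times that do not depend on the state.

### New results

**Theorem A (all targets).** Let $N=1/(h\sqrt L)\ge1$ and $\ell=\log(eN\kappa M/\varepsilon)$. If
$$N\ge C\ell^{3/2}\min\{(1+\gamma)^{1/2}d^{1/4},\ d^{1/2}\}\qquad\text{and}\qquad 2^K\ge N,$$
then
$$t_{\rm mix}(\varepsilon,M)\le C\kappa\,(1+\ell/d)\log(M/\varepsilon).$$

An iteration costs at most $\min(2|O|,2^K)$ gradient evaluations. With the largest allowed step size and $2^K=O(N)$, the total cost is $\widetilde O(\kappa(1+\gamma)^{1/2}d^{1/4})$. With only a Lipschitz gradient it is $\widetilde O(\kappa d^{1/2})$.

**Theorem B (acceleration).** Let $U$ be convex, $N=\sqrt{C_P}/h\ge1$ and $\ell=\log(eN\kappa M/\varepsilon)$. If
$$N\ge C\ell^{3/4}\big(\kappa^{1/2}+L_H^{1/2}C_P^{3/4}\big)d^{1/4}\qquad\text{and}\qquad 2^K\ge N,$$
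then
$$t_{\rm mix}(\varepsilon,M)\le C\,C_P\,(\bar L+L\ell/d)\log(M/\varepsilon).$$

For example, let $U=\frac m2|x|^2+V$ with $V$ convex and $\Delta V\le md$. This allows $\kappa$ to be as large as $d$. NUTS then mixes in polylogarithmically many iterations. With $2^K=O(N)$ it uses $\widetilde O((\sqrt\kappa+L_H^{1/2}m^{-3/4})d^{1/4})$ gradients, the rate proved in [O26] for critically tuned kinetic Langevin.

Both theorems follow from the next one. In it, $n$ is a parameter of the analysis and not of the algorithm. We write $\mathbb P_x$ for the law of one iteration from $x$, and $\mathbb P=\int\mathbb P_x\,\mu(dx)$.

**Theorem C (orbit length determines mixing).** There are universal constants $c_0,\eta\in(0,1/2)$ and $n_0$ with the following property. Let $n$ be a power of two with $n_0\le n\le2^{K-1}$. Put
$$T=nh,\quad \tau=1+\frac{C_P}{T^2},\quad \delta=\frac{c_0\varepsilon^2}{M^2\tau},\quad p=4\log\frac n\delta,\quad \Gamma=\min\Big(L_H,\frac Lh\Big),$$
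and assume
$$\beta:=h^2(L+\Gamma T)\,p\sqrt{d+p}\le c_0. \tag{1}$$

*Upper bound.* We have $t_{\rm mix}(\varepsilon,M)\le C\tau\log(M/\varepsilon)$ in each of these cases:

* (a) $T^2L(1+p/d)\le c_0$.
* (b) $U$ is convex and $T^2(\bar L+Lp/d)\le c_0$.
* (c) $U$ is convex and
$$\mu\{x:\ \mathbb P_x(|O|<2n)>\eta\}\le\delta. \tag{2}$$

*Lower bound.* If $U$ is convex, $C_P$ is the optimal Poincaré constant, and $\mathbb P(|O|>n)\le1/\tau$, then $t_{\rm mix}(c,2)\ge c\,C_P/T^2$.

For log-concave targets and step sizes satisfying (1), this answers the question of [O25]. NUTS is ballistic when its orbits last a time of order $\sqrt{C_P}$, and slower by the factor $C_P/T^2$ when they last a shorter time $T$. For a common orbit duration with $a_\star\asymp1$, case (c) gives $\widetilde O(1)$ iterations, where [Bal26] gives $\widetilde O(\kappa^2)$ and $\widetilde O(\kappa^3)$.

**Proposition D (sharpness).** Let $h\le c$. There are Gaussian targets with $J\preceq I$ that have the following properties for every $K$.

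1. Given $\kappa\ge25$ and $d\ge C\log\kappa$, one has $C_P=\kappa$ and $t_{\rm mix}(c,2)\ge c\kappa$.
2. Given $d$ divisible by 7, another has condition number at most 16 and $\mathbb P(|O|<2^K)\le2^{K+2}e^{-cd}$.

Part 1 shows that the factor $\kappa$ in Theorem A is optimal. Part 2 shows that the U-turn rule may never fire, so a worst-case gradient bound has to depend on the cap $2^K$.

**Scope.** The step size and the metric are fixed, so warm-up adaptation is not analysed. The bounds hold for all $M$, but the rate $d^{1/4}$ needs $\log M$ to be polylogarithmic. I do not prove a lower bound in $d$.

### Method

The starting point is an idea of Oberdörster [O26]. He estimates a corrected leapfrog error under equilibrium only, and propagates it by telescoping $p$-th roots of densities along volume-preserving maps. He then localizes to an implicitly defined set of large equilibrium mass. Sections 3 and 4 adapt this idea and remove its need for strong convexity.

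Two new steps make it apply to NUTS.

* NUTS contracts the variance inside any dyadic block of its orbit on which the energy is nearly constant, whatever happens on the rest of the orbit (Lemma 1). We therefore never need to predict where it stops.
* The variance inside a leapfrog block of duration $T$ is comparable to the Dirichlet form of Langevin diffusion run for time $T^2$ (Proposition 9 and Section 6). This is a leapfrog counterpart of the space-time Poincaré arguments of [CLW23, EL24].

## 2. NUTS as a kernel on a binary tree

Let $H(x,v)=U(x)+|v|^2/2$, and let $\rho\propto e^{-H}$ be the density of $\hat\mu=\mu\otimes N(0,I)$. The leapfrog map with step $t$ is
$$\Phi_t(x,v)=\Big(x(t),\ v-\tfrac t2\big[\nabla U(x)+\nabla U(x(t))\big]\Big),\qquad x(t)=x+tv-\tfrac{t^2}2\nabla U(x).$$
It preserves volume, and $\Phi_t^{-1}=\Phi_{-t}$. Write $\Phi=\Phi_h$, $z=(x,v)$ and $z_j=(x_j,v_j)=\Phi^jz$.

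A block of consecutive states with endpoints $(x_\pm,v_\pm)$ *makes a U-turn* if $\min_\pm v_\pm\cdot(x_+-x_-)<0$. A block of length $2^j$ is *clean* if neither it nor any block obtained from it by repeated halving makes a U-turn. For a block $A$, let $\rho(A)$ be the sum of $\rho$ over its states. Let $\pi_A$ be the law on $A$ proportional to $\rho$.

**The algorithm.** From $x$, draw $v\sim N(0,I)$ and start with the block $A=\{z\}$. Repeat the following.

1. Let $A'$ be the adjacent block of the same length, on a side chosen by a fair coin.
2. If $A'$ is not clean, stop. Otherwise replace $A$ by $A\cup A'$.
3. Stop if the new block makes a U-turn or has $2^K$ states.

The final block is $O$. *Multinomial* selection returns the position of a sample from $\pi_O$. *Biased-progressive* selection keeps a candidate, initially $z$, and returns its final position. Each time $A'$ is merged with $A$, the candidate is replaced by a sample from $\pi_{A'}$ with probability $\min(1,\rho(A')/\rho(A))$.

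**Tree representation.** Encode the coins as the binary digits of a uniform $\sigma\in\{0,\dots,2^K-1\}$. Put $\zeta=\Phi^{-\sigma}z$ and $\zeta_i=\Phi^i\zeta$. The algorithm then climbs the binary tree with leaves $\zeta_0,\dots,\zeta_{2^K-1}$, starting from leaf $\sigma$. The orbit $O$ is the largest dyadic block containing $\sigma$ whose two halves are clean. Hence, for fixed $\zeta$, the orbits partition the leaves. By volume preservation, $(\zeta,\sigma)$ has density $2^{-K}\rho(\zeta_\sigma)$ under $\mathbb P$.

Both selection rules satisfy one recursion. Let $Q_B$ be the identity on a singleton $B$. If $B$ has halves $A,A'$, put
$$Q_B(i,\cdot)=\alpha_A\,\pi_{A'}+(1-\alpha_A)\,Q_A(i,\cdot),\qquad i\in A. \tag{3}$$
Here $\alpha_A=\rho(A')/\rho(B)$ for multinomial selection, and $\alpha_A=\min(1,\rho(A')/\rho(A))$ for biased-progressive selection. In both cases $\rho(A)\alpha_A=\rho(A')\alpha_{A'}$. By induction, $Q_B$ is $\pi_B$-reversible.

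Let $Q$ fix $\zeta$ and update $\sigma$ by $Q_O$. It is a self-adjoint contraction on $L^2(\mathbb P)$. Regard a function $f$ of the position $x$ as an element of $L^2(\mathbb P)$. Then $Pf=\mathbb E[Qf\mid x]$. This recovers the known reversibility of $P$, and it gives $\|Pf\|_2\le\|Qf\|_2$.

Fix a power of two $n\le2^{K-1}$. Let $\Pi$ be conditional expectation given $\zeta$ and the dyadic $n$-block containing $\sigma$. By volume preservation, the *block variance* of $f$ is
$$\mathcal V(f):=\|f-\Pi f\|_2^2=\frac1n\int\min_{b\in\mathbb R}\sum_{i=0}^{n-1}\rho(z_i)\,(f(x_i)-b)^2\,dz. \tag{4}$$
Let $\mathsf{Bal}$ be the event that $H$ oscillates by at most 2 on the $2n$-block containing $\sigma$. Put $\mathsf{Good}=\mathsf{Bal}\cap\{|O|\ge2n\}$. The events $\mathsf{Bal}$ and $\{|O|\ge2n\}$ depend only on $\zeta$ and that $2n$-block.

**Lemma 1.** $\ \|f\|_2^2-\|Pf\|_2^2\ge\frac15\|\mathbf 1_{\mathsf{Good}}(f-\Pi f)\|_2^2$.

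*Proof.* Fix $\zeta$ and an $n$-block $A$ on which $\mathsf{Good}$ holds. Let $\phi$ be supported on $A$, with $\pi_A\phi=0$. For the parent $B$ of $A$, (3) gives $Q_B\phi=(1-\alpha_A)Q_A\phi$, extended by zero outside $A$.

The same identity applies at each higher level. So $Q_O\phi=\theta\,Q_A\phi$ for some $0\le\theta\le1-\alpha_A$. Balance gives $\alpha_A\ge1/(1+e^2)>1/9$.

Consider the subspace of functions that vanish off $\mathsf{Good}$ and are annihilated by $\Pi$. We have shown that it is $Q$-invariant and that $Q$ has norm at most $8/9$ on it. Its orthogonal complement is also invariant, since $Q$ is self-adjoint. The projection of $f$ onto the subspace is $\mathbf 1_{\mathsf{Good}}(f-\Pi f)$, and $1-(8/9)^2>1/5$. ∎

## 3. One leapfrog step at equilibrium

In Sections 3–6 we rescale so that $L=1$. We fix $\delta\in(0,1/2)$ and a power of two $n\ge n_0$, and define $T,p,\Gamma,\beta$ as in Theorem C. We assume that $\beta$ is sufficiently small and that
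$$U\text{ is convex}\qquad\text{or}\qquad T\le1. \tag{5}$$
Put $D=\sqrt{d+p}$. Then $p\ge4$ and
$$h^2pD\le\beta,\qquad h^2\Gamma pD\le\beta/T,\qquad h^3\Gamma pD\le\beta/n .$$

### Notation for norms

Expectations and norms refer to $\hat\mu$ unless stated otherwise.

We write $\|X\|_{\rm hi}\lesssim b$ if, for every fixed $\lambda\ge1$, we have $\|X\|_{\lambda p}\le C_\lambda b$ once $\beta\le c_\lambda$. We write $\|X\|_{\rm lo}\lesssim b$ if the same holds for $\|X\|_r$, where $1/r=1/2+1/(\lambda p)$. The proofs use only finitely many values of $\lambda$, so the final constants are universal.

Define $q\in(2,4]$ by $1/q=1/2-1/p$. We use two rules.

**(R1)** By Hölder's inequality, an $L^2$ bound implies a lo bound. Multiplying by a factor with a hi bound preserves hi and lo bounds, and the bounds multiply. Also $\|XY\|_2\lesssim\|X\|_q\|Y\|_{\rm hi}$ and $\mathbb E|XY|\lesssim\|X\|_q\|Y\|_{\rm lo}$.

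**(R2)** If $|X|\le C$ and $\|X\|_{\rm lo}\lesssim b$ with $b\ge e^{-p}$, then $\|X\|_q\lesssim b$. Indeed, interpolating between the exponent conjugate to $q$ and $\infty$ gives $\|X\|_q\lesssim b^{1-4/(p+2)}\le e^4b$.

We also use Pisier's inequality [Pis86]. For a standard Gaussian vector $w$, a locally Lipschitz vector-valued map $F$, and $r\ge2$,
$$\|F(w)-\mathbb EF(w)\|_r\lesssim\sqrt r\,\big\|\|\nabla F(w)\|_F\big\|_r. \tag{6}$$

### Gradient moments

These facts are known; see [LST20, O26] for the concentration statement. We include the short proofs.

**Lemma 2.** For $0\le s<1/2$, we have $\mu(e^{s|\nabla U|^2})\le(1-2s)^{-d/2}$. In particular $\|\nabla U\|_r+\|v\|_r\lesssim\sqrt{d+r}$ for $r\ge2$. If $U$ is convex and $\mathsf m$ is a median of $|\nabla U|$, then $\mathsf m^2\le2\bar Ld$ and, for all $s>0$,
$$\mu\big(\big||\nabla U|-\mathsf m\big|\ge s\big)\le4e^{-s^2/4}.$$

*Proof.* Smoothness gives $1=\int e^{-U(x-\xi)}dx\ge e^{-|\xi|^2/2}\mu(e^{\xi\cdot\nabla U})$. Average the resulting bound on $\mu(e^{\xi\cdot\nabla U})$ over $\xi\sim N(0,2sI)$.

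A convex 1-smooth function satisfies
$$U\big(\tfrac{x+y}2\big)\le\tfrac12U(x)+\tfrac12U(y)-\tfrac18|\nabla U(x)-\nabla U(y)|^2.$$
By the Prékopa–Leindler inequality, $\mu(A)\mu(B)\le e^{-s^2/4}$ whenever $|\nabla U(x)-\nabla U(y)|\ge s$ on $A\times B$. Apply this to sublevel and superlevel sets of $|\nabla U|$. The bound on $\mathsf m$ is Markov's inequality. ∎

### Near-invariance of equilibrium

Define the volume-preserving half step
$$\Theta_a(x,v)=(x+aw,\ w),\qquad w=v-a\nabla U(x).$$
Then $\Theta_{-t/2}\circ\Phi_t=\Theta_{t/2}$.

**Lemma 3.** Let $\Xi$ be $\Theta_t$ or $\Phi_t$, with $|t|\le h$, and let $W=H\circ\Xi-H$. Then $\|e^{|W|}-1\|_{\rm hi}\lesssim\beta$. Consequently:

**(R3)** Composition with $\Xi$ preserves hi and lo bounds.

*Proof.* **Step 1: a divergence inequality.** Let $\nu\propto e^{-V}$ be a probability measure with $\nabla^2V\preceq I$. For a $C^1$ vector field $Y$, put $\nabla^*Y=\nabla V\cdot Y-\operatorname{div}Y$.

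If $\|\nabla Y\|_{\rm op}\le1/2$, then $x\mapsto x-Y(x)$ is a diffeomorphism and $\log\det(I-\nabla Y)\ge-\operatorname{div}Y-\|\nabla Y\|_F^2$. Changing variables gives
$$\nu\big(e^{\nabla^*Y-|Y|^2/2-\|\nabla Y\|_F^2}\big)\le1.$$
Apply this to $2Y$ and use Cauchy–Schwarz. We get
$$\nu(e^{\nabla^*Y})\le\nu\big(e^{2|Y|^2+4\|\nabla Y\|_F^2}\big)\qquad\text{if }\|\nabla Y\|_{\rm op}\le1/4. \tag{7}$$

**Step 2: the derivative of the energy.** Let $W_a=H\circ\Theta_a-H$. Differentiating in $a$ gives $W_a=\int_0^aB_s\circ\Theta_s\,ds$, where
$$B_s(y,w)=\nabla U(y)\cdot Y_1+w\cdot Y_2,\qquad Y_1=-s\nabla U(y-sw),\qquad Y_2=\nabla U(y)-\nabla U(y-sw).$$
Since $\operatorname{div}_yY_1+\operatorname{div}_wY_2=0$, we have $B_s=\nabla_y^*Y_1+\nabla_w^*Y_2$. The matrices $\nabla_yY_1$ and $\nabla_wY_2$ have operator norm at most $|s|$, and $|Y_i|\le|s|(|\nabla U(y)|+|w|)$. Cauchy–Schwarz, inequality (7) in each variable, and Lemma 2 give
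$$\mathbb Ee^{\theta B_s}\le e^{C\theta^2s^2d}\qquad\text{for }|s|\le h,\ |\theta s|\le c.$$

**Step 3: a bootstrap, as in Cruzeiro's argument [Cru83].** Let $\Sigma=\sup_{|s|\le h}\mathbb Ee^{W_s}$. It is finite, because smoothness gives $W_s\le s^2(|v|^2+|\nabla U|^2)$. For $X\ge0$, volume preservation and Cauchy–Schwarz give $\mathbb E[X\circ\Theta_s]\le\|X\|_2\Sigma^{1/2}$. By Jensen's inequality, for $|a|\le h$ and $|\theta|\le c/h^2$,
$$\mathbb Ee^{\theta W_a}\le\sup_{|s|\le h}\mathbb E\big[e^{\theta aB_s}\circ\Theta_s\big]\le e^{C\theta^2h^4d}\,\Sigma^{1/2}.$$
Taking $\theta=1$ shows that $\Sigma\le e^{Ch^4d}\lesssim1$.

**Step 4: the full step.** For $\Xi=\Phi_t$ and $a=t/2$, we have $W=W_a-W_{-a}\circ\Phi_t$. Hence
$$e^{\theta W}\rho=\big[e^{(2\theta+1)W_a}\rho\big]^{1/2}\big[(e^{-(2\theta+1)W_{-a}}\rho)\circ\Phi_t\big]^{1/2}.$$
Integrate, and use Cauchy–Schwarz and Step 3. For both choices of $\Xi$ we obtain $\mathbb E\exp\big(c|W|/(h^2\sqrt d)\big)\le C$. The first claim follows from $e^{|W|}-1\le|W|e^{|W|}$ and $ph^2\sqrt d\le\beta$.

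Finally, $\|(X\circ\Xi)e^{-W/r}\|_r=\|X\|_r$ for every $r\ge1$. Hölder's inequality now gives (R3). ∎

### The two remainders

Define
$$S(x)=\begin{cases}\frac{h^2}8\big(|\nabla U(x)|^2-\mathsf m^2\big)&\text{if $U$ is convex},\\ 0&\text{otherwise.}\end{cases}$$
The corrected density and the corrected energy error are
$$\tilde\rho=\rho e^S,\qquad \widetilde W=(H-S)\circ\Phi-(H-S).$$
Thus $\tilde\rho\circ\Phi=\tilde\rho\,e^{-\widetilde W}$. This correction goes back to [BP07] and is used in [B26a, O26]. Define also the force remainder
$$R_t(x,v)=\nabla U(x(t))-\nabla U(x)-J(x)\,(x(t)-x).$$

**Lemma 4.** For $|t|\le h$,
$$\|e^{|S|}-1\|_{\rm hi}\lesssim\beta,\qquad \|e^{|\widetilde W|}-1\|_{\rm hi}\lesssim\beta/n,\qquad \|R_t\|_{\rm hi}\lesssim\beta/T.$$

*Proof.* **The correction.** Lemma 2 gives $\|S\|_r\lesssim h^2\sqrt{r(d+r)}\lesssim rh^2\sqrt d$ for all $r\ge2$. So $\mathbb E\exp(c|S|/(h^2\sqrt d))\le C$, and the first bound follows as in Lemma 3.

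**The energy remainder.** Put $a=h/2$. Expanding the kinetic energy gives
$$H\circ\Phi-H=\big(\mathcal R+\tfrac{h^2}8\mathcal R'\big)\circ\Theta_a,$$
where
$$\mathcal R(y,w)=U(y+aw)-U(y-aw)-aw\cdot[\nabla U(y+aw)+\nabla U(y-aw)],$$
$$\mathcal R'(y,w)=|\nabla U(y+aw)|^2-|\nabla U(y-aw)|^2.$$
Both functions are odd in $w$. We estimate $\mathcal R$ as in [O26, App. B]. We have
$$\nabla_w\mathcal R=-a^2F,\qquad F=[J(y+aw)-J(y-aw)]\,w.$$
Always $|F|\le2|w|$. If $L_H<\infty$, symmetry of the weak third derivatives gives $\|\nabla_wF\|_F\le4aL_H|w|$. Moreover $\Delta U$ is then $\sqrt d\,L_H$-Lipschitz, so Gaussian integration by parts gives
$$|\mathbb E_wF|=a\big|\mathbb E_w[\nabla\Delta U(y+aw)+\nabla\Delta U(y-aw)]\big|\le2aL_H\sqrt d.$$
By (6), $\|F\|_{\rm hi}\lesssim h\Gamma\sqrt p\,D$. A second use of (6) gives $\|\mathcal R\|_{\rm hi}\lesssim h^3\Gamma pD\le\beta/n$.

If $U$ is convex, then $\widetilde W=\mathcal R\circ\Theta_a$. Otherwise $h\le1/n$ by (5), and we also bound $\mathcal R'$. Since $|\nabla_w\mathcal R'|\le4a(|\nabla U(y)|+|w|)$, inequality (6) gives $h^2\|\mathcal R'\|_{\rm hi}\lesssim h^3\sqrt p\,D\le\beta/n$.

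In both cases, (R3) gives $\|\widetilde W\|_{\rm hi}\lesssim\beta/n$. Also $|\widetilde W|\le|H\circ\Phi-H|+|S|+|S|\circ\Phi$, so $\|e^{|\widetilde W|}\|_{\rm hi}\lesssim1$. The second bound follows.

**The force remainder.** It suffices to show $\|R_t\|_{\rm hi}\lesssim h^2\Gamma pD$. We have $|R_t|\le2|x(t)-x|$ and $\|x(t)-x\|_{\rm hi}\lesssim hD$. This settles the case $\Gamma=1/h$.

Suppose $\Gamma=L_H$. Then $\|\nabla_vR_t\|_F\le hL_H|x(t)-x|$, so (6) gives
$$\|R_t-\mathbb E_vR_t\|_{\rm hi}\lesssim h^2L_H\sqrt p\,D.$$
With $b=-\frac{t^2}2\nabla U(x)$, the conditional mean is
$$\mathbb E_vR_t=\big[\mathbb E_v\nabla U(x+b+tv)-\nabla U(x+b)\big]+\big[\nabla U(x+b)-\nabla U(x)-J(x)b\big].$$
The function $y\mapsto\mathbb E_vU(y+tv)-U(y)=\int_0^ts\,\mathbb E_v\Delta U(y+sv)\,ds$ is $h^2L_H\sqrt d$-Lipschitz. This bounds the first bracket. The second is at most $L_H|b|^2/2$, and $\||b|^2\|_{\rm hi}\lesssim h^4D^2\le h^2D$. ∎

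## 4. Energy and U-turns along an orbit

The next lemma is the root-density telescoping argument of [O26].

**Lemma 5.** We have
$$\hat\mu\Big(\max_{|j|\le2n}|H(z_j)-H(z)|>1\Big)\le4ne^{-p}\le\delta.$$
In particular, $\mathbb P(\mathsf{Bal}^c)\le\delta$.

*Proof.* Let $\psi=\rho^{1/p}$ and $\tilde\psi=\tilde\rho^{1/p}$. Lemma 4 and the inequality $|e^{s/p}-1|\le(e^{|s|}-1)/p$ give
$$\|\psi-\tilde\psi\|_{L^p(dz)}\lesssim\frac\beta p,\qquad \|\tilde\psi\circ\Phi-\tilde\psi\|_{L^p(dz)}\lesssim\frac\beta{np}.$$
Composition with $\Phi$ is an isometry of $L^p(dz)$. Telescoping gives, for $|j|\le2n$,
$$\big\|e^{-(H\circ\Phi^j-H)/p}-1\big\|_p=\|\psi\circ\Phi^j-\psi\|_{L^p(dz)}\lesssim\beta/p.$$
If $|H\circ\Phi^j-H|>1$, the function in the first norm has modulus at least $1/(2p)$. By Markov's inequality this has probability at most $(C\beta)^p\le e^{-p}$. Sum over $j\ne0$. ∎

**Lemma 6.** Fix $\eta>0$ and let $2n\le2^K$. If $n_0$ is large and $c_0$ is small in terms of $\eta$, then each of conditions (a) and (b) in Theorem C implies (2).

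*Proof.* Put $g=2\sqrt{d+p}$ in case (a), and $g=\sqrt{2\bar Ld}+3\sqrt p$ in case (b). Then $Tg\le C\sqrt{c_0d}$, and Lemma 2 gives $\mu(|\nabla U|>g)\le e^{-p}$. By volume preservation,
$$\hat\mu\big(|\nabla U(x_j)|>g,\ |H(z_j)-H(z)|\le1\big)\le e^{1-p}.$$
Together with Lemma 5, this shows that the event $E=\{\max_{|j|\le2n}|\nabla U(x_j)|>g\}$ has probability at most $20ne^{-p}$. By Markov's inequality,
$$\mu\{x:\mathbb P_x(E)>\eta/2\}\le40ne^{-p}/\eta\le\delta.$$
For small $c_0$ we also have $\mathbb P(|v|\le6Tg)\le\eta/2$, in every dimension.

Suppose $E$ fails and $|v|>6Tg$. Every full-step and half-step velocity between indices $-2n$ and $2n$ is then within $2Tg<|v|/3$ of $v$. Any two such vectors have positive inner product. Each displacement $x_+-x_-$ is $h$ times a sum of half-step velocities. So no block in this range makes a U-turn, and $|O|\ge2n$. ∎

## 5. Block variance dominates Langevin diffusion

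Let $\mathcal L=-\Delta+\nabla U\cdot\nabla$ on $L^2(\mu)$. We use three standard facts.

* $C_c^\infty$ is a core for $\mathcal L$ [Wie85].
* Bochner's identity holds: $\|\mathcal LG\|_2^2=\|\nabla^2G\|_2^2+\mu(\nabla G\cdot J\nabla G)$. Hessians carry the Frobenius norm.
* If $J\succeq-\varkappa I$ with $\varkappa\ge0$, then $\|\nabla e^{-s\mathcal L}f\|_\infty\le(\varkappa+\frac1{2s})^{1/2}\|f\|_\infty$. This follows from the reverse local Poincaré inequality [BGL14, §4.7].

For $G$ in the domain of $\mathcal L$, put
$$[G]^2=T^2\|\nabla G\|_2^2+T^4\|\mathcal LG\|_2^2,\qquad \mathcal AG=v\cdot\nabla^2G\,v-\nabla U\cdot\nabla G.$$
Gaussian integration gives $\mathbb E_v\mathcal AG=-\mathcal LG$ and $\|\mathcal AG\|_2^2=2\|\nabla^2G\|_2^2+\|\mathcal LG\|_2^2$. Bochner's identity and (5) then give
$$\|\nabla^2G\|_2+\|J\nabla G\|_2+\|\mathcal AG\|_2\lesssim[G]/T^2. \tag{8}$$
In the convex case this uses $0\preceq J^2\preceq J$. In the other case it uses $\|\nabla G\|_2\le[G]/T\le[G]/T^2$.

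For a function $\phi$ of the position, define the differences
$$\partial\phi=\phi(x_1)-\phi(x),\qquad \partial^2\phi=\phi(x_1)-2\phi(x)+\phi(x_{-1}).$$

**Lemma 7 (discrete Bochner inequality).** For $G$ in the domain of $\mathcal L$,
$$\|\partial G-h\,v\cdot\nabla G\|_{\rm lo}+\|\partial^2G\|_{\rm lo}\lesssim\frac{[G]}{n^2}, \tag{9}$$
$$\Big\|\partial^2G-\int_{-h}^h(h-|t|)\,(\mathcal AG)\circ\Phi_t\,dt\Big\|_{\rm lo}\lesssim\sqrt\beta\,\frac{[G]}{n^2}. \tag{10}$$

*Proof.* By (8) and (R3), all terms are continuous in the graph norm of $\mathcal L$. So we may take $G\in C_c^\infty$.

Write $(y,w)=\Phi_t(x,v)$ and $\xi=\nabla U(y)-\nabla U(x)$. Then
$$\dot x(t)=w+\tfrac t2\xi,\qquad \ddot x(t)=-\nabla U(y)+\xi. \tag{11}$$
Regard $\xi$ as a function of $(y,w)$. Since $(x,v)=\Phi_{-t}(y,w)$,
$$\xi=J(y)\big(tw+\tfrac{t^2}2\nabla U(y)\big)-R_{-t}(y,w). \tag{12}$$
Also $|\xi|\le|tw+\frac{t^2}2\nabla U(y)|$, so $\|\xi\|_{\rm hi}\lesssim hD$. By (11),
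$$\frac{d^2}{dt^2}G(x(t))=(\mathcal AG+e_t)\circ\Phi_t,\qquad e_t=t\,\xi\cdot\nabla^2G\,w+\tfrac{t^2}4\,\xi\cdot\nabla^2G\,\xi+\xi\cdot\nabla G.$$

Under $\hat\mu$ we have $\|\nabla^2G\,w\|_2=\|\nabla^2G\|_2$. So the first two terms of $e_t$ have lo norm $\lesssim(h^2D+h^4D^2)\|\nabla^2G\|_2$. For the third term, (12) and Lemma 4 give
$$\|\xi\cdot\nabla G\|_{\rm lo}\lesssim(h+h^2D)\|J\nabla G\|_2+\frac\beta T\|\nabla G\|_2.$$
By (8) and $h\le\sqrt\beta$, we obtain $\|e_t\|_{\rm lo}\lesssim\sqrt\beta\,[G]/T^2$.

Now apply (R3) and Taylor's formula with integral remainder to $t\mapsto G(x(t))$. Since $h^2/T^2=n^{-2}$, both claims follow. ∎

**Lemma 8 (shorter steps).** If $\phi$ is bounded and $|t|\le h$, then $\|\phi(x(t))-\phi(x)\|_{\rm lo}\lesssim\|\partial\phi\|_2$.

*Proof.* Let $\phi_1(x)=\mathbb E_v\phi(x_1)$. Then $\|\phi-\phi_1\|_2\le\|\partial\phi\|_2$, so (R3) handles the contribution of $\phi-\phi_1$.

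Differentiating the Gaussian density gives
$$\nabla\phi_1=h^{-1}\big(I-\tfrac{h^2}2J\big)\,\mathbb E_v[v\,\partial\phi].$$
By Bessel's inequality, $h\|\nabla\phi_1\|_2\le2\|\partial\phi\|_2$. By (11), $\frac d{dt}\phi_1(x(t))=[(w+\frac t2\xi)\cdot\nabla\phi_1]\circ\Phi_t$. Its lo norm is $\lesssim(1+h^2D)\|\nabla\phi_1\|_2$. Integrate in $t$. ∎

### The resolvent decomposition

Fix a measurable $f$ with $|f|\le1$. Put
$$G=(I+T^2\mathcal L)^{-1}f,\qquad u=f-G=T^2\mathcal LG,\qquad \mathcal K(f)=\Big\langle f,\frac{T^2\mathcal L}{I+T^2\mathcal L}f\Big\rangle.$$
The form $\mathcal K$ is the Dirichlet form of Langevin diffusion run for an exponential time of mean $T^2$. We have
$$\mathcal K(f)=T^2\|\nabla G\|_2^2+\|u\|_2^2=[G]^2.$$
Since $G=\int_0^\infty e^{-s}e^{-sT^2\mathcal L}f\,ds$, the gradient bound above and (5) give
$$|G|\le1,\qquad |u|\le2,\qquad T|\nabla G|\le3. \tag{13}$$

Set $k^2=\mathcal K(f)+\delta$, and note that $k/n^2\ge e^{-p}$. Rule (R2) applies to the bounded functions $u$, $h\nabla G$, $\partial G$ and $\partial^2G$. With (9) it gives
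$$\|u\|_q\lesssim k,\qquad \|\partial G\|_q+\|h\,v\cdot\nabla G\|_q\lesssim\frac kn,\qquad \|\partial^2G\|_q\lesssim\frac k{n^2}. \tag{14}$$
Here $\|v\cdot\nabla G\|_q\lesssim\|\nabla G\|_q$ because $q\le4$. Factoring a difference of squares and using (9), (14) and (R1), we also get
$$\mathbb E\big|(\partial G)^2-(h\,v\cdot\nabla G)^2\big|\lesssim k^2/n^3. \tag{15}$$

**Proposition 9.** If $\beta$ and $1/n$ are sufficiently small, then $k^2\lesssim\mathcal V(f)+\delta$.

*Proof.* Define a flux and its discrete divergence by
$$\Psi=\tilde\rho\,\partial G,\qquad Z=\frac{\Psi-\Psi\circ\Phi^{-1}}\rho=e^S\Big[\partial^2G-\big((e^{\widetilde W}-1)\,\partial G\big)\circ\Phi^{-1}\Big].$$
Since $(\partial G)\circ\Phi^{-1}(x,v)=-\partial G(x,-v)$, this function has the same $L^q$ norm as $\partial G$. Lemma 4, (R3) and (14) give
$$\|Z-\partial^2G\|_2\lesssim\frac{\beta k}{n^2},\qquad \|Z\|_2\lesssim\frac k{n^2},\qquad \|\Psi/\rho\|_2\lesssim\frac kn. \tag{16}$$
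The first estimate relies on the corrected error being of size $\beta/n$ and not merely $\beta$.

For a bounded function $\phi$ of the position, put
$$I(\phi)=\int\partial\phi\,\Psi\,dz=-\mathbb E[\phi Z].$$
We bound $I(f)=I(G)+I(u)$ from both sides.

**Step 1: upper bound.** Let $a_i=\min(i+1,\,n-1-i)/n$ for $-1\le i\le n-1$. Then $a_{-1}=a_{n-1}=0$, $|a_i-a_{i-1}|\le1/n$ and $\sum_ia_i=n/4$. For any real $b$, summation by parts gives
$$\sum_{i=0}^{n-2}a_i\,(\partial f\,\Psi)(z_i)=-\sum_{i=0}^{n-1}(f(x_i)-b)\,(\rho Y_i)(z_i),\qquad Y_i=(a_i-a_{i-1})\frac\Psi\rho+a_{i-1}Z.$$
By (16), $\|Y_i\|_2\lesssim k/n^2$. Let $b=b(z)$ be the minimizer in (4), integrate in $z$, and apply Cauchy–Schwarz. This gives
$$\frac n4|I(f)|\le(n\mathcal V(f))^{1/2}\Big(\sum_i\|Y_i\|_2^2\Big)^{1/2},\qquad\text{so}\qquad n^2|I(f)|\lesssim k\sqrt{\mathcal V(f)}. \tag{17}$$

**Step 2: the term $I(G)$.** We have $I(G)=\mathbb E[e^S(\partial G)^2]$. By Lemma 4, (14) and (15),
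$$n^2I(G)=T^2\|\nabla G\|_2^2+O\big((\beta+1/n)k^2\big). \tag{18}$$

**Step 3: the term $I(u)$.** By (10), (14) and (16),
$$I(u)=-\int_{-h}^h(h-|t|)\,\mathbb E\big[u(x)\,(\mathcal AG)\circ\Phi_t\big]\,dt+O\big(\sqrt\beta\,k^2/n^2\big).$$
Put $\omega=\|\partial f\|_2+k/n$, so that $\|\partial u\|_2\lesssim\omega$. Lemma 8 and (R2) give $\|u(x(t))-u(x)\|_q\lesssim\omega$. By (8) and (R3), replacing $u(x)$ by $u(x(t))$ changes the expectation by $O(\omega k/T^2)$.

After this replacement, a change of variables and Lemma 3 give
$$\mathbb E\big[(u\,\mathcal AG)\circ\Phi_t\big]=\mathbb E\big[u\,\mathcal AG\,e^{-(H\circ\Phi_{-t}-H)}\big]=-\langle u,\mathcal LG\rangle+O(\beta k^2/T^2).$$
Since $\mathcal LG=u/T^2$ and $\int_{-h}^h(h-|t|)\,dt=h^2$, we conclude that
$$n^2I(u)=\|u\|_2^2+O\big(\sqrt\beta\,k^2+\omega k\big). \tag{19}$$

**Step 4: the one-step term.** For any real $b$,
$$\min(\rho(z_i),\rho(z_{i+1}))\,\partial f(z_i)^2\le2\rho(z_i)(f(x_i)-b)^2+2\rho(z_{i+1})(f(x_{i+1})-b)^2.$$
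Sum over $0\le i\le n-2$, minimize over $b$, and integrate. This gives
$$(n-1)\,\mathbb E\big[\min(1,e^{H-H\circ\Phi})(\partial f)^2\big]\le4n\mathcal V(f).$$
Lemma 5 then gives $\|\partial f\|_2^2\lesssim\mathcal V(f)+\delta$.

Now add (18) and (19), and use (17) and Step 4:
$$k^2-\delta\le Ck\sqrt{\mathcal V(f)+\delta}+C(\sqrt\beta+1/n)\,k^2.$$
For small $\beta$ and $1/n$ the last term is absorbed, and the claim follows. ∎

## 6. Proofs of the theorems

**Proposition 10.** Let $2n\le2^K$, and let $\eta$, $\beta$ and $1/n$ be sufficiently small. The following hold for every $f$ with $|f|\le1$.

1. If (2) holds, then $\|f\|_2^2-\|Pf\|_2^2\ge c\,\mathcal K(f)-C\delta$.
2. In all cases, $\langle f,(I-P)f\rangle\lesssim\mathcal K(f)+\delta+\mathbb P(|O|>n)$.

*Proof.* Let $E$ be an event determined by $\zeta$ and the $n$-block containing $\sigma$. We bound the block variance of $f=u+G$ on $E$.

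The event $\mathsf{Bal}^c$ contributes at most $4\delta$. For $u$, we have $\|\mathbf 1_E(u-\Pi u)\|_2^2\le\mathbb E[u^2\mathbf 1_E]$. For $G$, let $A$ be an $n$-block on which $\mathsf{Bal}$ holds. Then $\pi_A(i)\ge e^{-2}/n$ for all $i\in A$, so
$$\operatorname{Var}_{\pi_A}G\le n\sum_{i\in A}\partial G(\zeta_i)^2\le e^2n^2\,\pi_A\big((\partial G)^2\big).$$
Combining these bounds with (15) gives
$$\|\mathbf 1_E(f-\Pi f)\|_2^2\lesssim\delta+\frac{k^2}n+\mathbb E\Big[\big(u^2+(T\,v\cdot\nabla G)^2\big)\mathbf 1_E\Big]. \tag{20}$$

*Part 1.* Take $E=\{|O|<2n\}$. Condition on $x$ and use $\mathbb E_v(v\cdot\nabla G)^4=3|\nabla G|^4$. The last term of (20) is at most
$$\sqrt3\int\big(u^2+T^2|\nabla G|^2\big)\,\mathbb P_x(E)^{1/2}\,d\mu\lesssim\sqrt\eta\,k^2+\delta,$$
by (2) and (13). Hence
$$\|\mathbf 1_{\mathsf{Good}}(f-\Pi f)\|_2^2\ge\mathcal V(f)-C(\sqrt\eta+1/n)k^2-C\delta.$$
By Proposition 9, this is at least $ck^2-C\delta$ when $\eta$ and $1/n$ are small. Apply Lemma 1.

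*Part 2.* Taking $E$ to be the whole space in (20) gives $\mathcal V(f)\lesssim k^2$. The function $f'=\mathbf 1_{\{|O|\le n\}}\Pi f$ is constant on each orbit, so $Qf'=f'$. Therefore
$$\langle f,(I-P)f\rangle=\langle f-f',(I-Q)(f-f')\rangle\le2\mathcal V(f)+2\,\mathbb P(|O|>n).\qquad∎$$

### Proof of Theorem C

First fix $\eta$ as in Proposition 10. Then take $n_0$ large and $c_0$ small.

*Upper bound.* Condition (5) holds in all three cases. Condition (2) holds by assumption or by Lemma 6. The spectral theorem and the Poincaré inequality give $\mathcal K(f)\ge\operatorname{Var}_\mu(f)/\tau$. So for $|f|\le1$ with $\mu f=0$, Proposition 10 gives the weak Poincaré inequality
$$\|Pf\|_2^2\le(1-c/\tau)\|f\|_2^2+C\delta.$$
The kernel $P$ preserves this class of functions. Iterating gives $\|P^jf\|_2^2\le e^{-cj/\tau}+C\tau\delta$. For $f=\mathbf 1_A-\mu(A)$, we get
$$|\nu P^j(A)-\mu(A)|^2\le M^2\|P^jf\|_2^2\le M^2e^{-cj/\tau}+Cc_0\varepsilon^2.$$
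This is at most $\varepsilon^2$ when $c_0$ is small and $j\ge C\tau\log(M/\varepsilon)$.

*Lower bound.* By Milman's theorem [Mil09], a log-concave measure with optimal Poincaré constant $C_P$ admits a 1-Lipschitz function $\phi$ with $\mu\phi=0$ and $\mu|\phi|\ge c_1\sqrt{C_P}$. Here $c_1\in(0,1]$ is universal.

Let $\phi_b$ be $\phi$ truncated to $[-b,b]$, with $b=4\sqrt{C_P}/c_1$. Since $\mu\phi^2\le C_P$, we have $\mu|\phi-\phi_b|\le c_1\sqrt{C_P}/4$. So $f=(\phi_b-\mu\phi_b)/(2b)$ satisfies
$$|f|\le1,\qquad \mu f=0,\qquad \|f\|_2\ge c,\qquad \mathcal K(f)\le T^2\|\nabla f\|_2^2\le T^2/C_P.$$
Since $\delta\le1/\tau\le T^2/C_P$, Proposition 10 gives $\langle f,(I-P)f\rangle\lesssim T^2/C_P$.

Take $\nu=(1+f)\mu$. The inequality $1-s^j\le j(1-s)$ on $[-1,1]$ gives
$$2\,\mathrm{TV}(\nu P^j,\mu)\ge\langle f,P^jf\rangle\ge\|f\|_2^2-j\,\langle f,(I-P)f\rangle. \tag{21}$$
The right side is bounded below by a constant for $j\le c\,C_P/T^2$. ∎

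### Proofs of Theorems A and B

Put $\Lambda=L(1+\ell/d)$ for Theorem A, and $\Lambda=\bar L+L\ell/d$ for Theorem B. In both cases $1\le C_P\Lambda\le\kappa(1+\ell)$. For a small constant $c_2\le1/2$, choose a power of two $n$ such that
$$\tfrac12c_2\Lambda^{-1/2}<T=nh\le c_2\Lambda^{-1/2}.$$
Then $2n\le N\le2^K$ and $\tau\le5C_P\Lambda/c_2^2$. Consequently $p\le C(\ell+\log(1/c_2))$.

The left side of condition (a), respectively (b), is therefore at most $Cc_2^2\log(e/c_2)$. Fix $c_2$ so that this is at most $c_0$. The assumed lower bound on $N$, with a large enough constant, then gives $n\ge n_0$.

It remains to check (1). In the settings of Theorems A and B, respectively,
$$\beta\lesssim N^{-2}\big(1+\min(\gamma,N)\big)\ell^{3/2}\sqrt d,\qquad \beta\lesssim N^{-2}\big(\kappa+L_HC_P^{3/2}\big)\ell^{3/2}\sqrt d.$$
The lower bounds on $N$ make $\beta\le c_0$. Theorem C gives $t_{\rm mix}(\varepsilon,M)\lesssim C_P\Lambda\log(M/\varepsilon)$. ∎

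## 7. Proof of Proposition D

We use concentration of the Gaussian U-turn diagnostic, as in [BO24, O25]. The target in part 1 is of the two-scale type studied in [O25]. Part 2 is related to the looping observed in [BO24] for special step sizes.

Consider one coordinate with potential $\omega^2x^2/2$, where $0<\omega\le1$. Define $\theta$ by $\sin(\theta/2)=h\omega/2$. Put $\hat\omega=(\sin\theta)/h$ and $y=\hat\omega x$. A leapfrog step rotates $(y,v)$ by the angle $\theta$. Starting from equilibrium, this pair is a centred Gaussian with covariance $I+O(h^2)$ at every step.

For a block of $b$ states, put $\psi=(b-1)\theta$. Then
$$\hat\omega\,v_\pm(x_+-x_-)=v_\pm^2\sin\psi\pm v_\pm y_\pm(1-\cos\psi).$$
So the contribution of this coordinate to either diagnostic has
$$\text{mean}\quad\frac{\sin\psi+O(h^2\min(\psi,1))}{\hat\omega}\qquad\text{and sub-exponential norm}\quad O\Big(\frac{\min(\psi,1)}{\hat\omega}\Big). \tag{22}$$
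Given the coins, different coordinates contribute independently.

**Part 1.** Choose a power of two $b_0$ such that $\theta=3\pi/(2(b_0-1))$ lies in $[h/4,h]$. Give $d-1$ coordinates the corresponding frequency, which lies in $[1/5,1]$. Give the remaining coordinate $x^{(1)}$ the frequency $\kappa^{-1/2}$. Then $C_P=\kappa$.

On a block of $b_0$ states, the first group has $\sin\psi=-1$. The remaining coordinate contributes a term of sub-exponential norm $O(b_0h)=O(1)$. By (22) and Bernstein's inequality, the block makes a U-turn with probability at least $1-Ce^{-cd}$. Hence $\mathbb P(|O|>b_0)\le Ce^{-cd}\le1/\kappa$, for every $K$.

The largest displacement of $x^{(1)}$ within $b_0$ steps has second moment $O(1)$. So $f=\sin(x^{(1)}/\sqrt\kappa)$ satisfies $\mu f=0$, $\|f\|_2\ge c$ and $\langle f,(I-P)f\rangle\lesssim1/\kappa$. Apply (21).

**Part 2.** For $s\in\{1,2,4\}$, put $\theta_s=2\pi s/(7b_0)$, where the power of two $b_0$ is chosen so that $\theta_4\in(h/2,h]$. Give $sd/7$ coordinates the frequency corresponding to $\theta_s$. These frequencies lie in $[1/9,1]$, and their ratios are at most 4.

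The three weights $(sd/7)/\hat\omega_s$ agree up to factors $1+O(h^2)$. By (22), each diagnostic on a block of $b$ states has mean
$$\frac{d}{7\hat\omega_1}\Big[\sum_s\sin((b-1)\theta_s)+O\big(h^2\min(bh,1)\big)\Big].$$

If $2\le b\le b_0/2$, all three angles lie in $(0,4\pi/7)$. The sum is then at least $c\min(bh,1)$.

If $b\ge b_0$ is a power of two, we use that doubling permutes $\{1,2,4\}$ modulo 7. The sum is then
$$\sin\frac{2\pi}7+\sin\frac{4\pi}7+\sin\frac{8\pi}7+O(h)=\frac{\sqrt7}2+O(h).$$

In both cases the mean is at least $c\,d\min(bh,1)$. By Bernstein's inequality, a given dyadic block makes a U-turn with probability at most $4e^{-cd}$. The tree has fewer than $2^K$ blocks of length at least two. A union bound finishes the proof. ∎
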